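\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hF}{\mathscr{F}}
\newcommand{\hH}{\mathscr{H}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vep}{\varepsilon}
\newcommand{\1}{\mathbf{1}}

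\title{Universality of the Bolthausen--Sznitman coalescent\\ for branching random walks with selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a branching random walk whose population is held near a size $N$ by selection.
In 2006, Brunet, Derrida, Mueller and Munier predicted that, whatever the details of the model, its genealogy is the Bolthausen--Sznitman coalescent on the time scale $\log^3N$.
Berestycki, Berestycki and Schweinsberg later obtained this coalescent for a branching Brownian motion with absorption, where particles do not interact.
In this work, we prove the prediction for \emph{every} selection rule that reads only positions, spares the $N$ rightmost particles, and leaves at most $N^{1+o(1)}$ particles per unit length.
The rule may be random, non-monotone and history dependent, and the initial condition is arbitrary.
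This includes the $N$-branching random walk.
The reproduction law satisfies a smoothness condition, and integrability conditions weaker than those of A\"id\'ekon's theorem on the maximum.
Finally, we show that the predicted constant in the time scale fails just beyond A\"id\'ekon's conditions, where $\pi$ must be replaced by the first zero of a Bessel function.
\end{abstract}

\tableofcontents

\section{Introduction}

In a branching random walk, every particle is replaced at each generation by a brood of children, whose displacements form an independent copy of a point process $\cL$ on $\R$.
We write $V(u)$ for the position of a particle $u$ and $|u|$ for its generation.
Broods may be infinite, and we assume that
\begin{equation}\label{A1}
\P(\cL(\R)\ge1)=1,\qquad \P(\cL(\R)\ge2)>0.
\end{equation}
With $X=\sum_{\ell\in\cL}\e^{\ell}$, we use the boundary case normalization and ask for a finite variance:
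\begin{equation}\label{A2}
\E[X]=1,\qquad \E\Big[\sum_{\ell\in\cL}\ell\e^{\ell}\Big]=0,\qquad \sigma^2=\E\Big[\sum_{\ell\in\cL}\ell^2\e^{\ell}\Big]<\infty.
\end{equation}
Large broods are controlled by the assumption that the limit
\begin{equation}\label{A3}
\chi=\lim_{z\to\infty}z^2\,\E\big[X\1_{\{X>\e^z\}}\big]\in[0,\infty)
\end{equation}
exists.
The usual condition $\E[X(\log_+X)^2]<\infty$ implies \eqref{A3} with $\chi=0$.
Lastly, we assume that there are $\kappa\in(0,1)$, $\eta>0$ and a non-empty point process $\cL'$ such that
\begin{equation}\label{A4}
\P(\cL\in\cdot)\ge\kappa\,\P(U+\cL'\in\cdot),
\end{equation}
where $U$ is uniform on $[-\eta,\eta]$ and independent of $\cL'$.
This holds as soon as, with positive probability, there are $d$ children whose displacements have a joint density bounded below on a cube of $\R^d$: take $\cL'$ uniform on a smaller cube.

We now add selection.
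A \emph{configuration} is a point measure on $\R$ with finitely many atoms in each half-line $[x,\infty)$.
At each generation, a \emph{selection rule} chooses a part of the configuration of children, and the other children are removed.
The choice is a measurable function of the present and past configurations and of an independent random variable.
Particles sharing a position are ordered uniformly at random.
Thus the rule sees positions, but not the family tree.
Given integers $N\le N^+$, we require that at each generation
\begin{itemize}
\item[(S1)] the $N$ rightmost children are kept (all of them if there are fewer than $N$);
\item[(S2)] no interval of length one contains more than $N^+$ of the particles that are kept.
\end{itemize}
Keeping exactly the $N$ rightmost children defines the $N$-\emph{branching random walk}.
One may also let the population size vary between $N$ and $N^+$ in response to the state of the system.
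One may keep the $N$ rightmost children in each interval $[i,i+1)$.
One may protect the $N$ leaders and cull the others at random.

Let us recall some earlier results.
Brunet and Derrida~\cite{BD} predicted that selection reduces the speed by $\pi^2\sigma^2/(2\log^2N)$.
This was proved for the $N$-branching random walk by B\'erard and Gou\'er\'e~\cite{BG}, and under weaker assumptions by Mallein~\cite{Mallein}.
Brunet, Derrida, Mueller and Munier~\cite{BDMM06,BDMM07} then predicted that, throughout this universality class, ancestral lines merge on the time scale $\log^3N/(\pi^2\sigma^2)$ according to the coalescent of Bolthausen and Sznitman~\cite{BS}.

They verified the form of the coalescent in an exactly solvable model with infinite limiting speed, which was extended in~\cite{CM}.
Berestycki, Berestycki and Schweinsberg~\cite{BBS} proved the prediction for branching Brownian motion absorbed at a deterministic line.
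Schweinsberg~\cite{Sch17} obtained the same coalescent for a Moran model with beneficial mutations.
Maillard~\cite{Maillard} determined the fluctuations of the position of the $N$-branching Brownian motion started from a prescribed profile, and pointed out that his couplings do not preserve the genealogy.
We know of no published proof of the prediction for an $N$-branching random walk satisfying \eqref{A2}.

The mergers are caused by upper moderate deviations.
In $t\asymp\log^2N$ generations, a particle inside the front occasionally sends a descendant a distance of order $\sqrt t$ ahead, and that descendant founds a macroscopic family.
For the walk without selection, Chataignier and Luo~\cite{CL} recently gave an equivalent for the probability of such a deviation of the maximum, under the assumptions of A\"id\'ekon~\cite{Aidekon}.
Here we determine the effect of these deviations on a population under selection, without strengthening their integrability assumptions.
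We do not use their theorem.
Its counterpart for the size of a family is Proposition~\ref{prop:exc}.

In what follows, $C$ and $c$ are positive constants that do not depend on $N$, on the rule or on the initial configuration.
Limits are taken as $N\to\infty$, and ``w.h.p.'' means with probability tending to one.
For $D\subset\R$, we write $LD=\{Lx:x\in D\}$.

\subsection{Main result}

The Bolthausen--Sznitman coalescent $(\Pi(s))_{s\ge0}$ on $\{1,\dots,n\}$ starts from singletons.
It is driven by a Poisson point process on $[0,\infty)\times(0,1)$ with intensity $\mathrm ds\,x^{-2}\mathrm dx$.
At each point $(s,x)$, every block is selected independently with probability $x$, and the selected blocks merge~\cite{Pitman}.

Let $\pi_\chi$ be the first positive zero of the Bessel function $J_\nu$, where $\nu=\sqrt{1/4+2\chi/\sigma^2}$.
Then $\pi_0=\pi$, and $\pi_\chi>\pi$ when $\chi>0$.
Set
\[
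c_N=\frac{\log^3N}{\pi_\chi^2\,\sigma^2}.
\]

\begin{theorem}\label{th:main}
Assume \eqref{A1}--\eqref{A4}.
For each $N$, take a selection rule satisfying \textup{(S1)} and \textup{(S2)}, with $\log N^+/\log N\to1$, and a non-empty initial configuration satisfying \textup{(S2)}.
Let $0\le s_1<\dots<s_d$, and let $T_N$ be integers with $\liminf T_N/c_N>s_d$.
Choose $n$ distinct particles uniformly among the $N$ rightmost of generation $T_N$.
Let $\Pi_N(s)$ be the partition of $\{1,\dots,n\}$ that groups those with the same ancestor in generation $T_N-\lfloor sc_N\rfloor$.
Then
\[
(\Pi_N(s_1),\dots,\Pi_N(s_d))\longrightarrow(\Pi(s_1),\dots,\Pi(s_d))\quad\text{in law}.
\]
\end{theorem}

The proof shows that generation $T_N$ contains at least $N$ particles w.h.p.

\begin{remark}
The sequences of rules and of initial configurations are arbitrary, so the convergence is uniform in both.
In particular, it holds in any stationary regime.
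\end{remark}

\begin{remark}
When $\chi=0$, the time scale is the one predicted in~\cite{BDMM07}.
When $\chi>0$, the coalescent is the same but the predicted constant is wrong, so the condition $\E[X(\log_+X)^2]<\infty$ is close to optimal for the prediction.
A related change in Bramson's logarithmic correction was found by Bouin and Henderson~\cite{BH}.
\end{remark}

\begin{remark}
Assumption~\eqref{A4} prevents the rule from reading ancestry off the positions.
It excludes lattice walks, which we do not treat.
\end{remark}

\subsection{Strategy of the proof}

Let $L=\log N$.
The front occupies a strip of width $L$, and selection acts within $o(L)$ of its lower end.
This uncertainty changes the growth of a family by a factor $1+o(1)$ in $L^2$ generations, but by a factor $\e^{o(L)}$ in $L^3$ generations.
We therefore cannot approximate the population forward in time by a branching process, as is done in~\cite{BBS}.

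Instead, we cut the family tree into \emph{excursions} lasting about $L^2$ generations.
The cuts are made in the middle of the strip, by a variant of the splitting technique of Athreya and Ney~\cite{AN} and Nummelin~\cite{Num}.
The rule cannot see how the excursions are glued together.
Given all the excursions, ancestral lines are then coalescing Markov chains.
Two chains meet only in one of a bounded number of large excursions, and near each of these a relative precision $o(1)$ is enough.

It remains to find the law of the large excursions.
A tail of order $1/y$ for family sizes is known to produce the Bolthausen--Sznitman coalescent~\cite{Sch03}.
In~\cite{BBS,Maillard}, this tail comes from the limit of the derivative martingale.
For branching random walks, the corresponding result of~\cite{BIM} needs stronger assumptions than ours.
We use instead the identity
\begin{equation}\label{eq:key}
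\int_\R\e^{-x}\,\1_{\{\e^xW>y\}}\dd x=\frac Wy\qquad(W\ge0,\ y>0),
\end{equation}
which also underlies the quasi-stationarity of exponential Poisson processes~\cite{RA}.
The starting points of the excursions have intensity proportional to $\e^{-x}\mathrm dx$, so \eqref{eq:key} turns a tail estimate into a first moment.
The constant is obtained by differentiating the principal eigenvalue of the strip with respect to its width.

Section~\ref{s:prelim} collects the basic tools and Section~\ref{s:front} locates the front.
Section~\ref{s:dec} constructs the excursions and Section~\ref{s:exc} studies their law.
Section~\ref{s:small} discards the small ones.
Theorem~\ref{th:main} is proved in Section~\ref{s:proof}, and Section~\ref{s:app} gives applications.

\section{Preliminaries}\label{s:prelim}

\subsection{Construction of the process}

Set
\[
L=\log N,\qquad\tau=\lfloor L^2\rfloor,\qquad\lambda=\pi_\chi^2\sigma^2/2,
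\]
and fix $A$ with $s_d<4\lambda A<\liminf T_N/c_N$.
We may condition on the randomness of the rule and on the process up to any given generation.
It is thus enough to treat deterministic rules and initial configurations, with final generation
\[
T=(2K+1)\tau+r_0,\qquad K=\lfloor AL\rfloor,
\]
where the constant $r_0$ is chosen in Lemma~\ref{lem:Nth}.
\emph{From now on we add $\lambda t/\tau$ to all positions in generation $t$.}
This does not affect (S1) or (S2).

Each potential particle $v$ carries independent \emph{marks}.
These are a Bernoulli variable $\iota_v$ of parameter $\kappa$, copies $U_v,\cL'_v$ of $U,\cL'$, a point process $\cL''_v$, and a uniform variable $U'_v$ on $[0,1]$.
Its brood is $U_v+\cL'_v$ if $\iota_v=1$, and $\cL''_v$ otherwise.
By \eqref{A4}, we can choose the law of $\cL_v''$ so that the brood has the law of $\cL$.
Let $X(v)$ be the corresponding copy of $X$.
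The marks define the \emph{free} descendants of a particle, for which selection is ignored.
The particles of the process with selection are called \emph{living}, and $\hF_t$ is the history up to generation $t$.

The \emph{weight} of a set $G$ of particles is $\operatorname{wt}(G)=\sum_{v\in G}\e^{V(v)}$.
Let $\e^{\Theta_t}$ be the weight of the living particles of generation $t$, and translate so that $\Theta_0=0$.
By (S1) and (S2), in generation $t$,
\begin{gather}
\text{no particle strictly above $\Theta_t-L$ is removed,}\label{eq:safe}\\
\text{the living particles in $(-\infty,z]$ have weight at most $2N^+\e^z$.}\label{eq:low}
\end{gather}
The process $\e^{\Theta_t-\lambda t/\tau}$ is a supermartingale.
Markov's inequality and a union bound show that w.h.p., for all $t\le L^4$, all $t'\in[t,t+\tau]$ and all living $v$ of generation $t$,
\begin{equation}\label{eq:up}
\Theta_{t'}\le\Theta_t+\sqrt L,\qquad V(v)+\log_+X(v)\le\Theta_t+\sqrt L.
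\end{equation}

\begin{lemma}\label{lem:S1}
\begin{enumerate}
\item A branching random walk with killing, started from some of the living particles, can be coupled with our process as follows.
As long as its size has not exceeded $N$, it has no more particles above any level than our process.
\item There are $a,a'>0$ and $g>1>g'>0$ with the following property.
If $q$ living particles are above $x$, then, with conditional probability at least $1-2\e^{-cq}$, the next generation has at least $gq\wedge N$ living particles above $x-a$, and at least $g'q\wedge N$ above $x+a'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), give the same brood to the $i$-th rightmost particles of the two systems, as in~\cite{BG}.
By (S1), the order is preserved at each step.
For (ii), choose $a$ with $\E[\cL([-a,\infty))\wedge a]>1$ and $a'$ with $\P(\max\cL\ge a')>0$.
Then use Hoeffding's inequality and (S1).
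\end{proof}

\subsection{Spinal decomposition and a second moment bound}

Consider the free descendants of one particle at $x$.
For a non-negative function $F$ of the marked tree and of a particle, the spinal decomposition~\cite{Lyons} reads
\begin{equation}\label{eq:mto}
\E_x\Big[\sum_{|v|=t}\e^{V(v)}F(v)\Big]=\e^{x+\lambda t/\tau}\,\hE_x[F(w_t)].
\end{equation}
Under $\hP_x$, the spine $w_0,\dots,w_t$ has positions $S_0=x,S_1,\dots,S_t$.
The pairs formed by the marks of $w_i$ and the step $S_{i+1}-S_i$, for $i<t$, are i.i.d., and all other marks keep their original law.
The steps have mean $\lambda/\tau$ and variance $\sigma^2$, and are non-lattice by \eqref{A4}.
By \eqref{A3}, $z^2\,\hP(\log X(w_0)>z)\to\chi$ as $z\to\infty$.

Let $v_i$ be the ancestor of $v$ in generation $i$.
The \emph{height} of the line $(v_i)_{t\le i\le t'}$ is
\[
V(v_{t'})\vee\max_{t\le i<t'}\big(V(v_i)+\log_+X(v_i)\big).
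\]
The line \emph{fits} in $(z_1,z_2)$ if its positions exceed $z_1$ and its height is less than $z_2$.

\begin{lemma}\label{lem:second}
Let $1\le t=O(\tau)$, and let $F(v)\in[0,1]$ vanish unless the line of $v$ has height at most $z$.
Then
\[
\E_x\Big[\Big(\sum_{|v|=t}\e^{V(v)}F(v)\Big)^2\Big]\le C\tau\e^{x+z}.
\]
\end{lemma}

\begin{proof}
Consider the pairs of distinct particles whose last common ancestor is $u$.
Given the marks of $u$ and of its ancestors, their mean contribution is at most
$C(\e^{V(u)}X(u))^2\1_{\{\e^{V(u)}X(u)\le\e^z\}}\le C\e^z\e^{V(u)}X(u)$.
Summing over one generation and taking expectations gives $C\e^{x+z}$.
The diagonal terms satisfy the same bound.
\end{proof}

\subsection{Random walk estimates}

A \emph{marked Brownian motion} consists of a Brownian motion $B$ with variance $\sigma^2$ and an independent Poisson process of points $(s,z)\in[0,\infty)\times(0,\infty)$ with intensity $\mathrm ds\,2\chi z^{-3}\mathrm dz$.
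Its height on a time interval is the supremum of the values $B_s$ and of the values $B_s+z$ at the Poisson points.
Fitting in an interval is defined as above.
If $\chi=0$, there are no Poisson points.

Divide time by $\tau$, and divide $S_i$ and $\log_+X(w_i)$ by $L$.
Donsker's theorem and the Poisson limit theorem hold jointly, with independent limits, so the spine converges to the marked Brownian motion.
We call this the \emph{invariance principle}.

For $D=(z_1,z_2)$, let $p^D_s(x,y)$ be the density of $B_s$, started from $x$, on the event that the path fits in $D$.
This is the Dirichlet heat kernel of $\frac{\sigma^2}2\partial_x^2-\chi(z_2-x)^{-2}$ on $D$.
It is continuous and positive.
Its principal eigenvalue is $\lambda/|D|^2$, with eigenfunction $\varphi_D(x)=\sqrt{z_2-x}\,J_\nu(\pi_\chi(z_2-x)/|D|)$.
For $|D|\in[1/2,2]$ and $s\ge1$,
\begin{equation}\label{eq:heat}
c\le\frac{p^D_s(x,y)}{\e^{-\lambda s/|D|^2}\varphi_D(x)\varphi_D(y)}\le C.
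\end{equation}
This is classical for $\chi=0$.
In general, it is the large time case of the Fourier--Bessel heat kernel estimates of~\cite{MSZ}.

Over $O(\tau)$ steps, the drift of $S$ is bounded.
Stone's local limit theorem~\cite{Stone} states that $\sqrt t\,\hP_0(S_t\in[y,y+\ell])$ differs from its Gaussian counterpart by $o(1)$ as $t\to\infty$, uniformly in $y$.
Together with Kozlov's estimate~\cite{Kozlov}, it gives, for $t\le3\tau$ and $z\ge0$,
\begin{equation}\label{eq:rw}
\sup_y\hP_0(S_t\in[y,y+1])\le\frac C{\sqrt{t+1}},\qquad\hP_0\Big(\max_{i\le t}S_i\le z\Big)\le\frac{C(1+z)}{\sqrt{t+1}}.
\end{equation}
Apply the second bound to the last $\lfloor t/2\rfloor$ steps read backwards, and the first bound to the other steps.
For all $x,y$, we obtain
\begin{equation}\label{eq:ballot}
\hP_x\Big(\min_{i\le t}S_i\ge y,\ S_t\in[y+z,y+z+1]\Big)\le\frac{C(1+z)}{t+1}.
\end{equation}
We also recall that the centered walk stays non-positive for $t$ steps with probability of order $t^{-1/2}$~\cite{Kozlov}.
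Conditioned to do so, it rescales to a negative Brownian meander~\cite{Bolthausen}.

\begin{lemma}\label{lem:llt}
Fix a bounded open interval $D$ and $s,\ell>0$.
Uniformly for $x,y$ in compact subsets of $D$,
\[
L\,\hP_{Lx}\big(\text{the spine fits in $LD$ up to time $\lfloor s\tau\rfloor$},\ S_{\lfloor s\tau\rfloor}\in[Ly,Ly+\ell]\big)\longrightarrow\ell\,p_s^D(x,y).
\]
\end{lemma}

\begin{proof}
Drop the fitting constraint during the last $\lfloor\theta\tau\rfloor$ steps.
By Stone's theorem and the invariance principle, the resulting quantity converges uniformly to its Brownian counterpart.
On the event that was added, the last steps contain an oscillation, or a value of $\log X$, larger than $cL$.
This has probability at most $C\theta$.
Given these steps, the endpoint constraint has probability at most $C/L$.
The error is thus at most $C\theta$, and the same holds for the limit process.
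Let $\theta\to0$.
\end{proof}

\section{Position of the front}\label{s:front}

Let $I=[-2/3,-1/3]$ and $I'=[-3/5,-2/5]$.
Write $Y(i)$ and $Y'(i)$ for the weights of the living particles of generation $i\tau$ in $LI$ and $LI'$.
This section proves the following result.

\begin{proposition}\label{prop:front}
There is $\vep=\vep_N\to0$, with $\vep\ge L^{-1/4}$ and $N^+\le N\e^{\vep^2L}$, such that w.h.p.
\[
|\Theta_t|\le\vep^2L\quad(t\le T),\qquad Y(i)\ge\e^{-\vep^2L}\quad(1\le i\le2K).
\]
Moreover, for each $\beta>0$, w.h.p.\ $Y(i')\ge c\,\e^{-\beta(i'-i)}Y(i)$ for all $1\le i\le i'\le2K$.
\end{proposition}

We first deal with the initial condition.

\begin{lemma}\label{lem:start}
For every $\delta>0$, w.h.p.\ $Y'(1)\ge\e^{-\delta L}$.
\end{lemma}

\begin{proof}
By \eqref{eq:low}, half of the initial weight lies in $[-2L,0]$.
Hence some interval $[x,x+1)$ contains $q\le N^+$ particles, with $q\e^x\ge c/L$.
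Fix a small $\theta>0$ and let $r=\lfloor\theta L\rfloor$.
We iterate Lemma~\ref{lem:S1}(ii).
If $q>\sqrt N$, then w.h.p.\ generation $r$ has at least $(q\wedge N)(g')^r$ particles above $x+a'r$.
If $q\le\sqrt N$, then w.h.p.\ it has at least $qg^{r/2}$ particles above $x-2ar$.
(When $q$ is bounded, \eqref{A1} first produces any prescribed number of particles, within a tight time and distance.)

In both cases, and because $\Theta_r\le\sqrt L$, some interval $[x',x'+1)$ contains $q'$ particles of generation $r$, where
\[
q'\ge\e^{c\theta L},\qquad x'\ge-(1-c\theta)L,\qquad -C\theta L\le z:=x'+\log q'\le\sqrt L.
\]
Consider the lines issued from these particles that fit in $(-(1-c\theta/2)L,\,z-c\theta L/2)$ until generation $\tau$ and end in $LI'$.
By \eqref{eq:safe} and \eqref{eq:up}, w.h.p.\ none of them is removed.
By \eqref{eq:mto} and the invariance principle, their weight has mean at least $c(\theta)\e^z$.
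By Lemma~\ref{lem:second}, its variance is at most $C\tau\e^{2z-c\theta L/2}$.
Chebyshev's inequality concludes, if $\theta$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:front}]
Fix a small $\delta>0$.
The constants $c,C$ below do not depend on $\delta$.

\emph{Growth.}
Fix $j\ge1$.
Consider the lines that start in $LI$ in generation $i\tau$, fit in $L(-1+2\delta,-2\delta)$ for $j\tau$ generations, and end in $LI$.
By \eqref{eq:mto}, the invariance principle and \eqref{eq:heat}, their weight has conditional mean at least $2c\,\e^{-C\delta j}Y(i)$, with $c,C$ independent of $j$.
Its conditional variance is $O(\tau\e^{-2\delta L}Y(i))$.
These lines are not removed while $\Theta\le\delta L$.
Thus, outside an event of probability $\e^{-\delta L/2}$, we have $Y(i+j)\ge c\,\e^{-C\delta j}Y(i)$ whenever $Y(i)\ge\e^{-\delta L}$ and $\Theta\le\delta L$ during these generations.

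Choose $j_0$ with $c\ge\e^{-\delta j_0}$, and iterate with steps of length at most $j_0$.
W.h.p., as long as $Y\ge\e^{-\delta L}$ and $\Theta\le\delta L$,
\begin{equation}\label{eq:growth}
Y(i')\ge c\,\e^{-C\delta(i'-i)}Y(i)\qquad(i\le i').
\end{equation}
The same holds for $Y'$.

\emph{One period.}
Let $i_0=\lfloor\delta L/(4\lambda)\rfloor$.
By the maximal inequality, w.h.p.\ $\Theta_t\le\delta L/2$ for all $t\le i_0\tau$.
By \eqref{eq:up}, all living lines then have height less than $\delta L$.
Lemma~\ref{lem:start} and \eqref{eq:growth} give inductively $Y'(i)\ge\e^{-C\delta^2L}$ for $1\le i\le i_0$.
Using \eqref{eq:up} again, we get $\Theta_t\ge-C\delta^2L$ for $t\le i_0\tau$.

For the upper bound, combine \eqref{eq:heat}, the invariance principle over a long fixed time, and the Markov property.
This gives
\[
\e^{\lambda t/\tau}\sup_x\hP_x\big(\text{the spine fits in $L(-1-\delta,\delta)$ between times $1$ and $t$}\big)\le C(\delta)\,\e^{C\delta t/\tau}.
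\]
Split each living line at its last visit to $(-\infty,-(1+\delta)L]$, or at time $0$ if there is no such visit.
By \eqref{eq:low}, the weight available at each splitting time is at most $1$.
Hence the living lines of length $t\le i_0\tau$ and height less than $\delta L$ have mean weight at most $C(\delta)(t+1)\e^{C\delta^2L}$.
So w.h.p.\ $|\Theta_t|\le C\delta^2L$ for all $t\le i_0\tau$.

\emph{Conclusion.}
These estimates are uniform in the initial configuration and in the rule.
Apply them, after recentering, to $O(1/\delta)$ consecutive periods covering $[0,T]$.
The recentered copies of $LI'$ stay inside $LI$ if $\delta$ is small.
So w.h.p.\ $|\Theta_t|\le C\delta L$ and $Y(i)\ge\e^{-C\delta L}$ throughout.
Letting $\delta\to0$ slowly gives $\vep$.
The last assertion is then \eqref{eq:growth} with $C\delta\le\beta$.
\end{proof}

We keep this $\vep$ from now on.
By \eqref{eq:safe} and \eqref{eq:up}, w.h.p., up to generation $T$,
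\begin{equation}\label{eq:strip}
\text{nothing is removed above $-(1-\vep)L$, and all living lines have height less than $\vep L$.}
\end{equation}

\section{Decomposition into excursions}\label{s:dec}

\subsection{Renewal particles}

Let $\cC_k$ be the set of living particles of generation $(2k-1)\tau$ in $LI$, and let $Y_k=Y(2k-1)$ be its weight.
Divide $LI$ into $\tau$ equal intervals, called \emph{cells}.
Put $D_0=(-5/6,-1/6)$ and $p=p_1^{D_0}$.
Let $p_*$ and $p^*$ be the minimum and maximum of $p$ on $[-3/4,-1/4]^2$.

\begin{definition}\label{def:ren}
Let $v$ be a particle of generation $2k\tau$, $k\ge1$, with ancestor $v'$ in generation $(2k-1)\tau$.
We call $v$ a \emph{renewal particle} of \emph{level} $k$ and cell $Q$ if
\begin{enumerate}
\item $V(v')\in LI$, and the line from $v'$ to $v$ fits in $LD_0$;
\item $\iota_v=1$ and $V(v)+U_v\in Q\subset[V(v)-\eta,V(v)+\eta]$;
\item $U'_v\le p_*/p(V(v')/L,V(v)/L)$.
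\end{enumerate}
\end{definition}

Condition (iii) erases the memory of $V(v')$.
By (ii), given the cell and the past, the \emph{departure point} $V(v)+U_v$ is uniform in $Q$.
Set
\[
m'=\E\Big[\sum_{\ell\in\cL'}\e^\ell\Big],\qquad\widehat\kappa=\hP(\iota_{w_0}=1)=\kappa m'\E[\e^U],\qquad\alpha=\e^\lambda\widehat\kappa p_*.
\]
The marks of one spine particle affect only one step, so the invariance principle extends to renewals.
In the limit, a renewal at time $2k$ requires that $B_{2k-1},B_{2k}\in I$ and that the path fits in $D_0$ between these times.
It then occurs with probability $\widehat\kappa p_*/p(B_{2k-1},B_{2k})$.
Hence, from any $B_{2k-1}\in I$, a renewal occurs with probability $\widehat\kappa p_*|I|$, at a position uniform in $I$.

A renewal is \emph{robust} if the line from $v'$ to $v$ fits in $L(-3/4,-1/4)$, both of its ends are in $LI'$, $\iota_v=1$, $|U_v|\le\eta/2$ and $U'_v\le p_*/p^*$.
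Such a particle is still a renewal particle after any translation of its line by at most $L/20$.

\begin{lemma}\label{lem:gap}
There are $\gamma>0$ and $\delta_0\in(0,1/20)$ such that, with $D_1=(-1-2\delta_0,2\delta_0)$, for large $N$, any starting point and generation, and any $t\ge1$,
\[
\e^{\lambda t/\tau}\,\hP\big(\text{the spine fits in $LD_1$ from step $1$ to step $t$, with no robust renewal}\big)\le C\e^{-\gamma t/\tau}.
\]
The corresponding bound holds for the marked Brownian motion.
\end{lemma}

\begin{proof}
Consider the marked Brownian motion killed when it ceases to fit in $D_1$, and its Doob transform by $\varphi_{D_1}$.
By \eqref{eq:heat}, the transformed process has a robust renewal at time $2k$ with probability at least $c_1>0$.
This holds whatever its position at time $2k-2$, and $c_1$ does not depend on $\delta_0$.
Also by \eqref{eq:heat}, the killed process started from $y$ survives for a unit of time with probability at most $C\varphi_{D_1}(y)$.
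So the Brownian probability at time $s$ is at most $C\e^{-\lambda s/|D_1|^2}(1-c_1)^{s/2}$.
For small $\delta_0$ and $\gamma$, this is at most $C\e^{-(\lambda+2\gamma)s}$.

Fix a large even integer $s$.
By the invariance principle, the probability for the spine over a stretch $[is\tau,(i+1)s\tau]$ is at most $\e^{-(\lambda+\gamma)s}$, uniformly in the starting point.
Here only renewals strictly inside the stretch are counted.
The Markov property concludes.
\end{proof}

The \emph{root} of a particle is its last strict ancestor that is a renewal particle.
A particle is \emph{regular} if it has a root at most $\vep L\tau$ generations earlier and its line after the root fits in $L(-1-\vep,\vep)$.

\begin{lemma}\label{lem:stray}
W.h.p., in every generation $t\in[\vep L\tau,T]$, the living particles that are not regular have weight at most $\e^{-c\vep L}$.
\end{lemma}

\begin{proof}
Let $t_0=t-\lfloor\vep L\tau\rfloor$.
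For a non-regular particle, let $t_1$ be the last generation in $[t_0,t]$ in which its line lies in $(-\infty,-(1+\vep)L]$.
Put $t_1=t_0$ if there is none.
On the event \eqref{eq:strip}, the line fits in $LD_1$ after $t_1$ and has no renewal strictly between $t_1$ and $t$.

In the first case, the weight available at $t_1$ is at most $2\e^{(\vep^2-\vep)L}$, by \eqref{eq:low}.
In the second case it is at most $\e^{\vep^2L}$, and Lemma~\ref{lem:gap} gives a factor $C\e^{-\gamma\vep L}$.
We conclude by \eqref{eq:mto}, Lemma~\ref{lem:gap}, Markov's inequality and a union bound over $t_1$ and $t$.
\end{proof}

\begin{lemma}\label{lem:count}
W.h.p., uniformly over $1\le k\le K$ and over cells $Q$, the number of living renewal particles of level $k$ and cell $Q$ is
\begin{equation}\label{eq:count}
R_{k,Q}=(1+o(1))\,Y_k\,n_Q,\qquad\text{where}\quad n_Q=\frac\alpha{m'L}\int_Q\e^{-y}\dd y.
\end{equation}
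Suppose moreover that each $\cC_k$ is partitioned in an $\hF_{(2k-1)\tau}$-measurable way.
Then w.h.p.\ the proportion of these particles that descend from a block $G$ is
\begin{equation}\label{eq:prop}
(1+o(1))\frac{\operatorname{wt}(G)}{Y_k}+e_{k,Q}(G),\qquad\text{with}\quad\sum_{k,Q,G}e_{k,Q}(G)^2\le\e^{-L/7}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:strip}, we may count free descendants of $\cC_k$.
By \eqref{eq:mto} and Lemma~\ref{lem:llt}, a particle at $x\in LI$ contributes on average
\[
(1+o(1))\,\e^{x+\lambda}\,\frac{\kappa|Q|}{2\eta}\,\frac{p_*}L\int\e^{-y}\1_{\{Q\subset[y-\eta,y+\eta]\}}\dd y=(1+o(1))\,\e^xn_Q.
\]
By Lemma~\ref{lem:second}, its contribution has variance at most $CL^6n_Q^2\e^{x-L/6}$.
The contributions of distinct particles are independent.
So the variances of the contributions of the blocks sum to at most $CL^6\e^{-L/6}Y_k^{-1}(Y_kn_Q)^2$.
Since $Y_k\ge\e^{-\vep^2L}$ and there are $O(L^3)$ pairs $(k,Q)$, Markov's inequality gives both claims.
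\end{proof}

\subsection{Ancestral lines as Markov chains}\label{s:chain}

We split each renewal particle in two.
As a \emph{leaf}, it records its line and its cell.
As a \emph{root}, it records its departure point and the brood $\cL'_v$.
The \emph{excursion} of a root consists of its free descendants, each line being stopped at its first renewal particle, which is recorded as a leaf.
The initial particles have excursions too, which we assign to level $0$.
Let $\mathbf P_x$ be the law of the excursion with departure point $x$, with generations counted from the root.
It does not depend on the level.

The process can now be built level by level.
Let $\hH_k$ be generated by the excursions of levels less than $k$, including the variables used to break ties.
These excursions determine the living particles up to generation $2k\tau$, hence $Y_k$ and the numbers $R_{k,Q}$.
For each cell $Q$, draw $R_{k,Q}$ independent excursions with law $|Q|^{-1}\int_Q\mathbf P_x\dd x$.
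Attach them to the living leaves of that cell by a uniform bijection.
Let $\cR_k$ be the set of their roots.

The rule reads only positions, and Definition~\ref{def:ren} never looks across an earlier level.
So the bijections are never used in the rest of the construction.
Therefore, \emph{given the environment $\hH=\hH_{K+1}$, the bijections are independent and uniform}.

Given $\hH$, define a Markov chain on the roots.
From a root of level $k$ and cell $Q$, it picks a uniform living leaf of that level and cell, and looks at the ancestor of this leaf in $\cC_k$.
If this ancestor is regular, the chain jumps to its root.
Otherwise the chain is killed.
Call this kernel $P_{k,Q}$.
The first step is made in the same way from a uniform particle among the $N$ rightmost of generation $T$.
The chain is stopped below level $\vep L$.

The ancestral lines of the sample follow such chains, except that lines at distinct roots of one cell pick their leaves without replacement.
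W.h.p.\ all the $R_{k,Q}$ exceed $\e^{L/4}$, so this changes the law by $o(1)$.
We may therefore construct the ancestral lines from $n$ independent copies of the chain.
Lines that reach the same root merge, and then follow the copy with the smallest index.

For $u\in\cR_k$, let $\xi_j(u)$ be the weight of the regular particles of $\cC_{k+j}$ with root $u$.
Put $D_{k,j}=Y_k^{-1}\sum_{u\in\cR_k}\xi_j(u)$.
By Lemmas~\ref{lem:stray} and~\ref{lem:count}, w.h.p., for all $\vep L\le k\le K$ and $u\in\cR_{k-j}$,
\begin{align}
Y_k&=(1+o(1))\sum_{j\ge1}D_{k-j,j}Y_{k-j},\label{eq:ren}\\
P_{k,Q}(u)&=(1+o(1))\,\xi_j(u)/Y_k+e_{k,Q}(u),\label{eq:Pu}\\
P_{k,Q}(\cR_{k-j})&=(1+o(1))\,D_{k-j,j}Y_{k-j}/Y_k+O(\e^{-L/14}),\label{eq:Plevel}
\end{align}
with errors $e_{k,Q}(u)$ as in \eqref{eq:prop}.
On the same event, the chain is killed after its first step with probability $o(1)$.
Finally, by Proposition~\ref{prop:front}, w.h.p.
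\begin{equation}\label{eq:Ylow}
Y_{k+j}\ge c\,\e^{-\gamma j/2}Y_k\qquad(1\le k\le k+j\le K).
\end{equation}

\section{Upper deviations for the weight of an excursion}\label{s:exc}

We bound $\xi_j(u)$ by quantities that do not involve the rule.
Let $\xi_j^\pm$ be the weight of the particles of generation $(2j-1)\tau$ of an excursion that lie in $LI$ and whose line after the root fits in $L(-1\mp\vep,\vep)$.
Then $\xi_j\le\xi_j^+$.
On the event \eqref{eq:strip}, also $\xi_j\ge\xi^-_j$ for $j\le\vep L/2$.
Set
\[
\Xi^\pm=\sum_{j\ge1}\xi_j^\pm,\qquad\overline\Xi=\sum_{j\ge1}\e^{\gamma j}\xi_j^+,\qquad\bN=\frac\alpha{m'L}\int_{LI}\e^{-x}\,\mathbf P_x\dd x.
\]
Let $E_k\in\hH_k$ be the event that $|\log Y_k|\le\vep^2L$ and that \eqref{eq:count} holds at level $k$.
W.h.p.\ all the $E_k$ hold.
The cells have length $O(1/L)$.
Hence, on $E_k$ and uniformly over non-negative functions $f$ of an excursion,
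\begin{equation}\label{eq:int}
\E\Big[\sum_{u\in\cR_k}f(u)\,\Big|\,\hH_k\Big]=(1+o(1))\,Y_k\,\bN[f].
\end{equation}
Every estimate below that is conditional on $\hH_k$ is understood on $E_k$.
Here is the main result of this section.

\begin{proposition}\label{prop:exc}
There is a probability distribution $(a_j)_{j\ge1}$, with $a_1>0$, $a_j\le C\e^{-2\gamma j}$ and mean $\mu$, such that, uniformly for $|\log y|\le2\vep^2L$,
\begin{enumerate}
\item $\bN[\xi_j^\pm\1_{\{\xi_j^\pm\le y\}}]\to a_j$ for each $j$;
\item $Ly\,\bN[\Xi^\pm>y]\to4\lambda\mu$.
\end{enumerate}
\end{proposition}

We start with an upper bound.

\begin{lemma}\label{lem:tail}
Let $\Xi=\sum_v\e^{V(v)}\Lambda_v$, where the sum is over the particles of an excursion whose line after the root fits in $L(-1-\vep,\vep)$.
Suppose that $\Lambda_v\ge0$ is a function of $|v|$ and of the marks of $v$ and its free descendants, with mean $\overline\Lambda_t$ when $|v|=t$.
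Then, for all $y>0$,
\[
\bN[\Xi]+Ly\,\bN[\Xi>y]\le C\sum_{t\ge1}\e^{-\gamma t/\tau}\,\overline\Lambda_t.
\]
In particular, $\bN[\overline\Xi]\le C$ and $\bN[\overline\Xi>y]\le C/(Ly)$.
\end{lemma}

\begin{proof}
Realize all the laws $\mathbf P_x$ by translating a single marked tree, started from $0$ with first brood $\cL'$.
Formula \eqref{eq:mto} holds for this tree, with an additional factor $m'$ and a different first step.
Cover $LI$ by a bounded number of intervals $[x_0,x_0+\delta_0L]$.
For $x$ in such an interval, we have $\Xi\le\e^xW$.
Here $W$ is the sum of $\e^{V(v)}\Lambda_v$ over the lines of the single tree that, once translated by $x_0$, fit in $LD_1$ and have no robust renewal before $v$.
The variable $W$ does not depend on $x$, and Lemma~\ref{lem:gap} bounds $\E[W]$ by the right-hand side.
Integrate over $x$, using \eqref{eq:key} for the second term.
\end{proof}

Next we compute the limiting constants.
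For a marked path on $[0,2j-1]$, let $\Phi_j$ be the conditional probability that it has no renewal, multiplied by the indicator that it starts and ends in $I$ and stays above $-1$.
Let $B$ start from $0$, and let $H$ be its height on $[0,2j-1]$.
Define
\begin{align*}
a_j(z)&=\alpha\e^{\lambda(2j-1)}\int_\R\E\big[\Phi_j(x+B)\1_{\{x+H<z\}}\big]\dd x,\\
b_j(z)&=\alpha\e^{\lambda(2j-1)}\,\E[\Phi_j(z+B-H)],
\end{align*}
and set $a_j=a_j(0)$ and $\mu=\sum_jja_j$.
Clearly $a_1>0$.
By Fubini's theorem, $a_j(z)=\int_{-\infty}^zb_j$.

The functional $\Phi_j$ is almost surely continuous at $B-H$.
Indeed, a discontinuity requires $H$ to exceed, by a prescribed positive amount, a value of $B$ at an integer time, or a minimum or a height over an interval with integer ends.
The two quantities are then almost surely attained in disjoint closed intervals with rational ends.
So their difference contains an independent Gaussian increment and has no atom.

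\begin{lemma}\label{lem:brown}
We have $a_j\le C\e^{-2\gamma j}$, $\sum_ja_j=1$ and $\sum_jb_j(0)=4\lambda\mu$.
\end{lemma}

\begin{proof}
Let $0\le z\le\delta_0$.
Lemma~\ref{lem:gap} gives $a_j(z)\le C\e^{-2\gamma j}$.
It also gives $b_j(z)\le C\e^{-2\gamma j}$, once the starting point $z-H\in I$ is rounded to a grid of mesh $\delta_0/2$.
Hence $\sum_jb_j$ is right-continuous at $0$.

Start the marked Brownian motion uniformly in $I$, and let $\mathsf T$ be its first renewal time.
Put $D=(-1,z)$ and $\lambda_z=\lambda/(1+z)^2$.
By the description of the limiting renewals after Definition~\ref{def:ren},
\[
a_j(z)=\e^{2\lambda j}\,\P(\mathsf T=2j,\ \text{the path fits in $D$ up to time }\mathsf T),
\]
and on this event $B_{\mathsf T}$ is again uniform in $I$.
Stop the martingale $\e^{\lambda_zs}\varphi_D(B_s)\1_{\{\text{the path fits in $D$ up to }s\}}$ at $\mathsf T$.
The remainder term vanishes by Lemma~\ref{lem:gap}.
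Dividing by the average of $\varphi_D$ on $I$, we find
\[
\sum_ja_j(z)\,\e^{-2j(\lambda-\lambda_z)}=1.
\]
For $z=0$ this says that $\sum_ja_j=1$.
Since $\lambda-\lambda_z\sim2\lambda z$ as $z\downarrow0$, it also gives
\[
\int_0^z\sum_jb_j=\sum_ja_j(z)\big(1-\e^{-2j(\lambda-\lambda_z)}\big)\sim4\lambda\mu z.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exc}]
Fix $J$.
In the single tree of Lemma~\ref{lem:tail}, set
\[
\zeta=\log\sum_{|v|\le2J\tau}\e^{V(v)},\qquad\text{so that}\quad\E[\e^\zeta]=O(\tau).
\]
Under $\hP$, take a spine of length $(2j-1)\tau$, with $j\le J$, and let $\mathsf H$ be its height.
Then $\zeta\ge\mathsf H$.
Given the spine and its marks, $\e^\zeta$ has mean $O(\tau^2\e^{\mathsf H})$.
Therefore
\begin{equation}\label{eq:zeta}
(\zeta-\mathsf H)/L\to0\quad\text{in $\hP$-probability}.
\end{equation}

(i) The invariance principle gives $\bN[\xi_j^\pm]\to a_j$.
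Fix $\delta>0$.
Integrating the tail bound of Lemma~\ref{lem:tail} shows that the values of $\xi_j^\pm$ in $(y,\e^{\delta L}]$ contribute at most $C\delta+o(1)$.
Larger values force $x+\zeta>\delta L$, where $x$ is the departure point, whereas the lines counted in $\xi_j^\pm$ have height less than $\vep L$.
By \eqref{eq:mto} and \eqref{eq:zeta}, these values contribute $o(1)$.
Let $\delta\to0$.

(ii) By Lemma~\ref{lem:tail}, $Ly\,\bN[\sum_{j>J}\xi_j^+>\theta y]\le C\e^{-\gamma J}/\theta$ for every $\theta>0$.
In view of Lemma~\ref{lem:brown}, it is enough to show that, whenever $|\log y|\le3\vep^2L$,
\begin{equation}\label{eq:goal}
Ly\,\bN\Big[\sum_{j\le J}\xi_j^\pm>y\Big]\longrightarrow\sum_{j\le J}b_j(0).
\end{equation}
Drop the constraint on the height from the definition of $\xi_j^\pm$.
This matters only if $x+\zeta\ge\vep L$, so it changes the left-hand side by $O(Ly\tau\e^{-\vep L})=o(1)$.

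Let $F_j(x,v)$ be the indicator that $x\in LI$ and that the line of $v$, translated by $x$, stays above $-(1\pm\vep)L$, has no renewal and ends in $LI$.
The left-hand side of \eqref{eq:goal} becomes $(\alpha/m')\E[\Gamma]$, where
\[
\Gamma=\int_\R y\,\e^{-x}\1_{\{\e^xW_x>y\}}\dd x,\qquad W_x=\sum_{j\le J}\ \sum_{|v|=(2j-1)\tau}\e^{V(v)}F_j(x,v).
\]
Fix $\delta>0$.
Define $\underline W$ and $\overline W$ by replacing $F_j(x,v)$ with its infimum and its supremum over $|x+\zeta|\le\delta L$.
The variables $W_x$, $\underline W$ and $\overline W$ are at most $\e^\zeta$.
So, whichever of them is used in the integral, the range $x<-\zeta-\delta L$ contributes nothing, and the range $x>-\zeta+\delta L$ contributes at most $y\e^{\zeta-\delta L}$.
By \eqref{eq:key},
\[
\underline W-y\e^{\zeta-\delta L}\le\Gamma\le\overline W+y\e^{\zeta-\delta L},
\]
and the error term has mean $o(1)$.
By \eqref{eq:mto},
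\[
\E[\overline W]=m'\sum_{j\le J}\e^{\lambda(2j-1)}\,\hE\Big[\sup_{|x+\zeta|\le\delta L}F_j(x,w_{(2j-1)\tau})\Big],
\]
and similarly for $\underline W$.
Let $N\to\infty$ and then $\delta\to0$.
By \eqref{eq:zeta}, the invariance principle and the continuity of $\Phi_j$ at $B-H$, the expectation under $\hP$ tends to $\E[\Phi_j(B-H)]$ in both cases.
This proves \eqref{eq:goal}.
\end{proof}

\section{Non-contributing excursions}\label{s:small}

Fix $\rho\in(0,1/2)$.
A root $u\in\cR_k$ is \emph{large} if $\Xi^+(u)>\rho Y_k$, and \emph{small} otherwise.
Let $h(u)$ be the probability, given $\hH$, that the chain visits $u$.
Let $h_0(u)$ be the probability that it does so at its first step.
We show that lines rarely merge at small roots.

\begin{proposition}\label{prop:small}
The chain is killed with probability $o(1)$, and
\[
\limsup_{N\to\infty}\E\Big[1\wedge\sum_{u\ \mathrm{small}}h(u)^2\Big]\le C\rho\log(1/\rho).
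\]
\end{proposition}

The first step needs a separate argument, because the sample lies in the region where the rule acts.

\begin{lemma}\label{lem:Nth}
For suitable constants $r_0$ and $C_1$, w.h.p.\ generation $T$ has at least $N$ living particles above $y_*=\log(Y_K/(NL^2))-C_1$.
\end{lemma}

\begin{proof}
Condition on $\hF_{(2K-1)\tau}$, and assume that $|\log Y_K|\le\vep^2L$.
Let $y=\log(Y_K/(NL^2))+C_2$, so that $y=-L+o(L)$.
Run a branching random walk from $\cC_K$ for $2\tau$ generations.
Keep only the lines that fit in $LD_0$ during the first $\tau$ generations, and in $(y,-L/6)$ throughout.
Let $q_t$ be its size after $t$ generations.
For $t\le\tau$, we have $\E[q_t]\le CY_K\e^{5L/6}$.
For $\tau\le t\le2\tau$, \eqref{eq:mto} and \eqref{eq:ballot} give
\[
\E[q_t]\le CY_K\e^{-y}L^{-2}\le N/2,
\]
if $C_2$ is large enough.

We claim that $\E[q_{2\tau}]\ge cN$.
Fix a small $\theta>0$, and read the last $\lfloor\theta\tau\rfloor$ centered steps of the spine backwards.
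Require that their partial sums stay in $[-L/10,0]$ and end below $-\sqrt\theta L$.
By the convergence to the meander, this has probability at least $c/(\sqrt\theta L)$, with $c$ independent of $\theta$.
Require also that $\log X\le L/10$ at each of these steps.
By \eqref{eq:rw}, this costs at most $CL^{-2}\sum_{i\le\theta\tau}i^{-1/2}\le C\sqrt\theta/L$.
For small $\theta$, a probability of order $1/L$ remains.

Given these steps, require that the earlier ones obey the fitting constraints and bring $S_{2\tau}$ into $[y+\lambda+1,y+\lambda+2]$.
By Lemma~\ref{lem:llt}, this has probability at least $c(\theta)/L$.
The resulting line is kept, so the claim follows from \eqref{eq:mto}.

By Lemma~\ref{lem:second}, each $q_t$ has variance at most $N^2\e^{-L/7}$.
Thus w.h.p.\ $\max_tq_t\le N$ and $q_{2\tau}\ge cN$.
By Lemma~\ref{lem:S1}(i), generation $(2K+1)\tau$ has w.h.p.\ at least $cN$ living particles above $y$.
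A bounded number $r_0$ of applications of Lemma~\ref{lem:S1}(ii) concludes.
\end{proof}

\begin{lemma}\label{lem:first}
The chain is killed at its first step with probability $o(1)$, and $\sum_uh_0(u)^2\to0$ in probability.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Nth}, w.h.p.\ each particle $v$ of generation $T$ is picked with probability at most
\begin{equation}\label{eq:pick}
CL^2\,Y_K^{-1}\,\e^{V(v)}f(V(v)),\qquad\text{where}\quad f(x)=\e^{y_*-x}\1_{\{x\ge y_*\}}.
\end{equation}
Since $f\le1$, the first claim follows from Lemma~\ref{lem:stray}.

For the second claim, we dominate $h_0(u)$ by a sum to which Lemma~\ref{lem:tail} applies.
Let $R$ be a power of $2$ of order $\sqrt\vep\,\tau$.
We work given $\hF_{T-R}$, assuming that $|\log Y_K|$ and $\Theta_{T-R}$ are at most $\vep^2L$.
Set
\[
g_r(x)=\hE_x\Big[f(S_r)\1_{\{\min_{i\le r}S_i>-(1+\vep)L\}}\Big].
\]
For $r\le R$, we have
\begin{equation}\label{eq:g}
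g_r\le\frac C{\sqrt{r+1}},\qquad g_R\le\frac{C\vep L}R,\qquad g_r(x)\le\frac{C\sqrt{r+1}}{L^2}\quad\text{if }x\ge-L/2.
\end{equation}
The first two bounds follow from \eqref{eq:rw} and \eqref{eq:ballot}.
For the third, either $f(S_r)\le\e^{-L/4}$, or one of the two halves of the walk descends by $L/10$.
In the latter case, apply Chebyshev's inequality to that half and \eqref{eq:rw} to the other.

The \emph{class} of a particle of generation $T$ is the largest $r\in\{1,2,4,\dots,R\}$ such that its line between $T-r$ and $T$ has height at most $-L/6$.
If there is no such $r$, the class is $0$.
Say that a particle $v''$ of generation $T-r$ has \emph{fallen} if the height of its line over the preceding $r\vee1$ generations exceeds $V(v'')+L/3$.
This property is translation invariant.
By Kolmogorov's inequality and \eqref{A3}, the spine has it with probability at most $C(r+1)/L^2$.
If a particle has class $r<R$, then its ancestor in generation $T-r$ has fallen or lies above $-L/2$.

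To bound $h_0(u)$, sum \eqref{eq:pick} over the regular particles of generation $T$ in the excursion of $u$, living or not.
For each class $r\ge1$, replace the sum by its conditional mean given the free particles up to generation $T-r$.
The resulting errors are centered and independent for distinct particles of generation $T-r$.
By Lemma~\ref{lem:second}, the total errors $e'(u)$ satisfy $\sum_ue'(u)^2\le\e^{-L/7}$ w.h.p.
By \eqref{eq:g}, we get
\[
h_0(u)\le\frac{\Xi'(u)}{Y_K}+|e'(u)|,\qquad\Xi'(u)=\sum_{v'}\e^{V(v')}\Lambda_{v'}.
\]
Here $v'$ ranges over the particles of generation $T-R$ in the excursion of $u$ whose line after the root fits in $L(-1-\vep,\vep)$, and
\[
\Lambda_{v'}=\frac{C\vep L^3}R+C\sum_{r<R}\ \sum_{v''}\e^{V(v'')-V(v')}\Big(\frac{L^2\1_{\{v''\text{ has fallen}\}}}{\sqrt{r+1}}+\sqrt{r+1}\Big).
\]
In this formula, $r$ ranges over the classes and $v''$ over the free descendants of $v'$ in generation $T-r$.
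The variable $\Lambda_{v'}$ depends only on marks, and its mean is at most $C(\vep L^3/R+\sqrt R)\le C\vep^{1/4}L$.

By Lemma~\ref{lem:tail} and \eqref{eq:int}, for $k=K-j$,
\[
\E\Big[\sum_{u\in\cR_k}1\wedge\Big(\frac{\e^{\gamma j/2}\,\Xi'(u)}{Y_k}\Big)^2\,\Big|\,\hH_k\Big]\le C\vep^{1/4}\e^{-\gamma j}.
\]
Summing over $j\ge0$ and using \eqref{eq:Ylow} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Killing was handled in Section~\ref{s:chain} and Lemma~\ref{lem:first}.
For $u\in\cR_k$, \eqref{eq:Pu}, \eqref{eq:Ylow} and the Cauchy--Schwarz inequality give, w.h.p.,
\[
h(u)-h_0(u)\le\sum_{j\ge1}\max_QP_{k+j,Q}(u)\le\frac{C\big(\Xi^+(u)\,\overline\Xi(u)\big)^{1/2}}{Y_k}+e''(u),
\]
where $\sum_ue''(u)^2=o(1)$.
Suppose that $u$ is small, and put $z=\overline\Xi(u)/Y_k$.
Since $\Xi^+\le\overline\Xi$, we have $\Xi^+(u)\overline\Xi(u)/Y_k^2\le z^2\wedge\rho z$.
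By \eqref{eq:int} and the tail bound on $\overline\Xi$, the sum of $1\wedge z^2\wedge\rho z$ over $\cR_k$ has conditional mean at most $C\rho\log(1/\rho)/L$.
There are $K=O(L)$ levels, and Lemma~\ref{lem:first} takes care of $h_0$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{s:proof}

For $u\in\cR_k$, define
\[
\mathsf x(u)=\frac{\Xi^+(u)}{\Xi^+(u)+\mu Y_k}.
\]
We show that these numbers form the Poisson process that drives the coalescent, and that the chain visits a large root $u$ with probability close to $\mathsf x(u)$.

\begin{lemma}\label{lem:poisson}
The point process $\sum_{1\le k\le K}\sum_{u\in\cR_k}\delta_{(4\lambda(K-k)/L,\ \mathsf x(u))}$ converges in law to a Poisson point process on $[0,4\lambda A]\times(0,1]$ with intensity $\mathrm ds\,x^{-2}\mathrm dx$.
\end{lemma}

\begin{proof}
By \eqref{eq:int} and Proposition~\ref{prop:exc}(ii), the conditional mean number of $u\in\cR_k$ with $\mathsf x(u)>x$ is
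\[
(1+o(1))\,\frac{4\lambda\mu}L\,\frac{1-x}{\mu x}=(1+o(1))\,\frac{4\lambda}L\int_x^1z^{-2}\dd z.
\]
The excursions of level $k$ are independent given $\hH_k$.
So, for continuous $f\ge0$ with compact support in $(0,1]$, uniformly in $k$,
\[
\E\Big[\e^{-\sum_{u\in\cR_k}f(\mathsf x(u))}\,\Big|\,\hH_k\Big]=\exp\Big(-\frac{4\lambda}L\int_0^1(1-\e^{-f(z)})z^{-2}\dd z+o(1/L)\Big).
\]
Successive conditioning yields the convergence of Laplace functionals.
\end{proof}

In particular, the number of large roots is tight.
W.h.p.\ their levels are at distance more than $3\vep L$ from each other and from $0$ and $K$.

\begin{lemma}\label{lem:visit}
For a large root $u\in\cR_k$, let $h(u\mid u')$ be the probability, given $\hH$, that the chain started from $u'$ visits $u$.
Then $h(u\mid u')-\mathsf x(u)\to0$ in probability, uniformly over the large roots $u$ and the roots $u'$ of level at least $k+\vep L$.
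\end{lemma}

\begin{proof}
\emph{The environment around a large root.}
Define $D^\pm_{k,j}$ like $D_{k,j}$, with $\xi_j^\pm$ in place of $\xi_j$.
For fixed $j$, and given $\hH_k$, we have $D_{k,j}^\pm\to a_j$ in probability, uniformly in $k$.
Indeed, by Lemma~\ref{lem:tail}, some term $\xi^\pm_j(u)/Y_k$ exceeds $1$ with probability $O(1/L)$, and the sum of the terms that do not has variance $O(1/L)$.
Its mean tends to $a_j$ by Proposition~\ref{prop:exc}(i).
Also, $\sum_j\e^{\gamma j}D^+_{k,j}$ has bounded conditional mean.
Both facts remain true if one given root is left out of the sums.

Each level contains on average at most $C/(\rho L)$ large roots, given the earlier levels.
Condition successively in the order of the levels, and use independence within a level.
For fixed $i$, the expected number of large roots $u$, of any level $k$, such that the other roots of level $k+i$ violate the above law of large numbers is $o(1)$.
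The expected number of those for which these other roots contribute more than $M(1+i^2)$ to $\sum_j\e^{\gamma j}D^+_{k+i,j}$ is at most $C/(\rho M(1+i^2))$.

Concerning the large roots themselves, $\max_{k,u}\overline\Xi(u)/Y_k$ is tight by Lemma~\ref{lem:tail}.
By Proposition~\ref{prop:exc}(ii), for each fixed $y>0$, w.h.p.\ no root satisfies $\Xi^-(u)\le yY_k<\Xi^+(u)$.

Consequently, for $M$ large, there are events of probability arbitrarily close to one on which \eqref{eq:ren}--\eqref{eq:Ylow} hold and, uniformly over the large roots $u\in\cR_k$,
\begin{align}
&D^+_{k+i,j}\le M(1+i^2)\e^{-\gamma j}\quad\text{for all }i,j,\label{eq:e1}\\
&D_{k+i,j}-a_j-\1_{\{i=0\}}\xi_j(u)/Y_k\to0\quad\text{for fixed }i,j,\label{eq:e2}\\
&(\Xi^+(u)-\Xi^-(u))/Y_k\to0.\label{eq:e3}
\end{align}
The rest of the proof is deterministic.
We consider a sequence of such environments, with a large root $u\in\cR_k$ in each.

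\emph{The limiting renewal equation.}
By \eqref{eq:ren}, \eqref{eq:Ylow} and \eqref{eq:e1}, the ratio $Y_{k+i}/Y_{k+i-1}$ is bounded away from $0$ and $\infty$ for each fixed $i\in\Z$.
Pass to a subsequence along which $Y_{k+i}/Y_k\to Z_i\in(0,\infty)$ and $\xi_j(u)/Y_k\to y_j$, for all $i$ and $j$.
By \eqref{eq:e1} and \eqref{eq:e3}, $\Xi^+(u)/Y_k\to y:=\sum_jy_j$.
By dominated convergence in \eqref{eq:ren},
\[
Z_i=\sum_{j\ge1}a_jZ_{i-j}+y_i\1_{\{i\ge1\}}\quad(i\in\Z),\qquad Z_0=1.
\]
Since $Z_{-j}\le C\e^{\gamma j/2}$, the sequence $(Z_i)_{i\le0}$ extends by recursion to a finite non-negative solution of $Z=a*Z$ on $\Z$.
By Deny's theorem~\cite{Deny}, when the support of $a$ generates $\Z$, every such solution is a mixture of exponential solutions.
Since $a$ is a probability distribution on the positive integers, the only exponential solutions are the constants.
So $Z_i=1$ for $i\le0$.

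For $i\ge1$, it follows that $Z_i=1+Z_i'$, where $Z_i'=y_i+\sum_{j<i}a_jZ'_{i-j}$.
By the renewal theorem, $Z_i'\to y/\mu$ as $i\to\infty$.

\emph{The probability of a visit.}
Start the chain at level $k+i$, with $i\ge1$ fixed.
By \eqref{eq:Pu} and \eqref{eq:Plevel}, in the limit it jumps to $u$ with probability $y_i/Z_i$, and to level $k+i-j$ with probability $a_jZ_{i-j}/Z_i$ for $j<i$.
These limits are uniform in the cell.
By induction on $i$, the probability of visiting $u$ tends to $Z_i'/Z_i$, uniformly in the starting root.
As $i\to\infty$, this ratio tends to $y/(y+\mu)=\lim\mathsf x(u)$.

Finally, start the chain at level $k+\vep L$ or above, and fix $J<J'$.
By \eqref{eq:Plevel}, \eqref{eq:Ylow} and \eqref{eq:e1}, it avoids all the levels in $[k+J,k+J']$ with probability at most
\[
o(1)+CM\sum_{i>J'}\sum_{i'<J}(1+i'^2)\,\e^{-\gamma(i-i')/2}.
\]
Let $J'\to\infty$ and then $J\to\infty$.
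The Markov property concludes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Consider the $n$ conditionally independent chains from which the ancestral lines are built.
W.h.p.\ none of them is killed.
A step spans at most $\vep L/2+1$ levels.
So, for each large root of level $k$, each chain visits a level in $[k+\vep L,k+2\vep L]$, and w.h.p.\ does so after passing all the large roots of higher level.
By Lemma~\ref{lem:visit} and the Markov property, the events that the $i$-th chain visits the large root $u$ are, given $\hH$, asymptotically independent, with probabilities $\mathsf x(u)$.

By Proposition~\ref{prop:small}, two of the chains visit a common small root with probability at most $Cn^2\rho\log(1/\rho)+o(1)$.
Outside this event, lines merge only at large roots.
By Lemma~\ref{lem:poisson}, in the time variable $4\lambda(K-k)/L$, the mergers at large roots converge to the Poisson construction of $\Pi$, restricted to the points with $x>\rho/(\rho+\mu)$.
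The omitted points cause a merger before time $4\lambda A$ with probability at most $Cn^2\rho$.

Let $\widehat\Pi_k$ be the partition that groups the sampled particles whose lines share a root of level at least $k$.
Letting $\rho\to0$, we obtain
\[
(\widehat\Pi_{k_1},\dots,\widehat\Pi_{k_d})\longrightarrow(\Pi(s_1),\dots,\Pi(s_d))\quad\text{in law, whenever }4\lambda(K-k_i)/L\to s_i.
\]
This also holds if some of the $s_i$ coincide.

Now let $t=T-\lfloor s_ic_N\rfloor$.
Lines that share a root of level at least $t/(2\tau)$ have the same ancestor in generation $t$.
Conversely, if no chain is killed, lines with the same ancestor in generation $t$ share a root of level at least $t/(2\tau)-\vep L$.
Since $c_N=L^3/(2\lambda)$, both of these levels $k$ satisfy $4\lambda(K-k)/L\to s_i$.
So $\Pi_N(s_i)$ lies between two partitions that converge jointly to $\Pi(s_i)$, and the theorem follows.
\end{proof}

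\section{Applications}\label{s:app}

\subsection{The model of Brunet, Derrida, Mueller and Munier}

In Model~A of~\cite{BDMM07}, each particle has $k\ge2$ children with i.i.d.\ displacements, and the $N$ rightmost children are kept.
Let $\Delta$ be one displacement, and let $v(\theta)=\theta^{-1}\log(k\,\E[\e^{\theta\Delta}])$ for $\theta>0$.

\begin{corollary}
Assume that $\Delta$ has a density bounded below on some interval, and that $v$ attains its minimum at a point $\theta_0$ near which it is finite.
Then the conclusion of Theorem~\ref{th:main} holds for Model~A, from any initial condition, with
\[
c_N=\frac{\log^3N}{\pi^2\,\theta_0^3\,v''(\theta_0)}.
\]
\end{corollary}

\begin{proof}
Replacing $\Delta$ by $\theta_0(\Delta-v(\theta_0))$ does not change the genealogy.
The new law satisfies \eqref{A1}--\eqref{A4}, with $\chi=0$ and $\sigma^2=\theta_0^3v''(\theta_0)$.
\end{proof}

This covers Gaussian displacements, and the uniform displacements simulated in~\cite{BDMM07}.

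\subsection{Sizes of the ancestral families}

\begin{corollary}
In the setting of Theorem~\ref{th:main}, fix $s\in(0,s_d]$.
Group the $N$ rightmost particles of generation $T_N$ according to their ancestor $\lfloor sc_N\rfloor$ generations earlier.
The ranked sizes of the groups, divided by $N$, converge in the sense of finite-dimensional distributions to the Poisson--Dirichlet law with parameters $(\e^{-s},0)$.
\end{corollary}

\begin{proof}
For every $n$, the partition $\Pi(s)$ is obtained by sampling from this Poisson--Dirichlet law~\cite{BS,Pitman}.
By Kingman's continuity theorem~\cite{Kingman}, convergence of the sampled partitions for all $n$ implies convergence of the ranked frequencies.
\end{proof}

\end{document}
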